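\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\U}{{\cal U}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\Div}{{\rm Div}}
\newcommand{\wV}{\widehat V}

\begin{document}

\title{Canonical bases for non-commutative cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
A collection of simple closed curves on a bordered surface $\Sigma$ defines a non-commutative cluster variety. We prove that if it has an admissible reddening sequence, then its ring of regular functions has a canonical basis parametrised by homotopy classes of paths on $\Sigma$. The basis does not depend on the seed and contains all cluster monomials. This is a non-commutative form of the Fock--Goncharov duality conjecture.

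The basis has a short intrinsic description. Paths are linearly ordered, and a basis element is the regular function with a given smallest term whose largest term is as small as possible.

The result covers Kontsevich's rank two recursions, all acyclic quivers, and all plabic fences. For every $m$, it gives a mapping class group invariant basis for the Goncharov--Kontsevich cluster variety of non-commutative rank $m$ local systems on an unpunctured surface, apart from a few small surfaces.
\end{abstract}

\section{Introduction}

{\bf Summary}. Goncharov and Kontsevich \cite{GK} showed that moduli spaces of local systems over a skew field are glued from non-commutative tori: the spaces of flat line bundles on spectral surfaces. The central prediction of commutative cluster theory is that regular functions on a cluster variety have a canonical basis, parametrised by tropical points \cite{FG2}. We prove the non-commutative counterpart. The tropical points turn out to be paths on the spectral surface.

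Section \ref{s1} contains the definitions and results. In Section \ref{s2} we show that mutations respect a linear order on paths. In Section \ref{s3} we control the poles of compositions of mutations. The basis is constructed in Section \ref{s4}, and the examples are treated in Section \ref{s5}.

\subsection{Non-commutative seeds and their canonical bases}\label{s1}

\paragraph{1. Paths and curves.}
Let $\Sigma$ be a compact connected oriented surface, and $B\subset\partial\Sigma$ a non-empty finite set. A {\it path} is a homotopy class of paths between points of $B$. Paths are concatenated from left to right, and form a free groupoid $\Pi$. Set
$$V:=\Z[\Pi],\qquad H:=H_1(\Sigma,B;\Z).$$
The {\it degree} of a path is its class in $H$. We consider combinations of paths with the same endpoints; any element of $V$ is a sum of those.

Let $X_N$ be the variety of functors $\rho:\Pi\to{\rm GL}_N(\mathbb C)$. It is a power of ${\rm GL}_N$. An element of $V$ gives a matrix valued function on each $X_N$. These functions determine it, since free groups are residually finite.

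A {\it curve} is an oriented simple closed curve up to isotopy. A crossing of a path $g$ with a curve $C$ is {\it positive} if $C$ passes from the right of $g$ to the left. Denote by $\langle g,C\rangle$ the sum of the signs. Cut $g$ at the crossings into pieces $g_0,\dots,g_r$, and let $\varepsilon_1,\dots,\varepsilon_r$ be the signs. For a function $f(z)$ set
$$T_f(g):=g_0\,f(C)^{\varepsilon_1}g_1\cdots f(C)^{\varepsilon_r}g_r,$$
where each copy of $C$ is based at the crossing. This depends only on the homotopy class of $g$, and is multiplicative. The map $\tw:=T_z$ is a Dehn twist. Set $T=T_C:=T_{1+z}$. Then $\rho\mapsto\rho\circ T$ is an automorphism of the open set $\det(1+\rho(C))\neq0$ in $X_N$.

\paragraph{2. Seeds.} We use the curve mutations of Shende, Treumann and Williams \cite{STW}.

\begin{definition}
A {\em seed} $t$ is a collection of curves $C_1,\dots,C_n$ such that the linear forms $\langle\ast,C_i\rangle$ on $H$ are independent. The mutation at $C=C_k$ is {\em admissible} if, for each $j$, all crossings of $C_j$ with $C$ in minimal position have the same sign. It produces the seed $t'$ with
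$$C_k':=C^{-1},\qquad C_j':=\tw^{-1}(C_j)\ \mbox{ if }\langle C_j,C\rangle<0,\qquad C'_j:=C_j\ \mbox{ otherwise}.$$
A function with the expression $F'$ in $t'$ has the expression $T(F')$ in $t$.
\end{definition}

Applying a diffeomorphism fixing $\partial\Sigma$ to the curves and paths of a seed is regarded as a change of its {\it chart}. Up to a change of chart, mutations are involutions.

From now on a seed means a seed obtained from a given one by admissible mutations. A {\it function} is a collection of matrix valued rational functions, one for each $N$.

\begin{definition}
The ring $\U$ of {\em regular functions} consists of the functions $F$ whose expression $F^s$ in every seed $s$ lies in $V$. A {\em cluster monomial} is a path which has no positive crossings with the curves of its seed.
\end{definition}

The classes $e_i:=[C_i]$ with their intersection numbers define a quiver, which undergoes the usual mutations. Go from $t$ to a seed $s$. At each step use $T$ if the class of the mutated curve is a non-negative combination of the $e_i$. If it is a non-positive one, use $T\circ\tw^{-1}$, and apply $\tw$ to the new curves. There are no other cases by Theorem \ref{DWZ}. We call the resulting chart of $s$ {\it $t$-normalized}. The classes of its curves are the $c$-vectors. The sequence is {\it reddening} if they are $-e_1,\dots,-e_n$ in some order. This is the usual condition on a sequence of quiver mutations \cite{M}.

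\paragraph{3. The order on paths.}
Compactify the universal cover of $\Sigma$ to a closed disc. Pick a lift $\widetilde\beta$ of a point $\beta\in B$. Paths starting at $\beta$ correspond to their endpoints on the boundary circle. We order them counterclockwise, starting from $\widetilde\beta$. This is an order of Nielsen--Thurston type, see \cite{SW}. So a non-zero $F\in V$ has a smallest term $\min F$ and a largest term $\max F$.

Put a path $g$ in minimal position with a curve $C$. Let $l(g)$ be the path obtained by inserting $C$ at each negative crossing. Identifying the path $g$ of $t$ with the path $l(g)$ of $t'$, for all mutations, we get the set of {\it non-commutative tropical points}.

\paragraph{4. The main result.}

\begin{theorem}\label{MT}
Assume that there is a reddening sequence of admissible mutations. Let $t$ be any seed and $g$ any path. Among the functions $F\in\U$ such that $F^t$ has the smallest term $g$ with coefficient $1$, there is a unique one, $\vartheta_g^t$, for which $\max F^t$ is the least possible. Furthermore:
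\begin{enumerate}
\item The functions $\vartheta^t_g$, $g\in\Pi$, form a $\Z$-basis of $\U$.
\item The basis does not depend on the seed: $\vartheta^t_g=\vartheta^{t'}_{l(g)}$ for each admissible mutation $t\to t'$.
\item In the seed $t$, every term of $\vartheta^t_g$ other than $g$ has degree $[g]+\sum d_ie_i$ with $0\neq d\in\N^n$.
\item If $g$ is a cluster monomial of $t$, then $\vartheta^t_g=g$.
\end{enumerate}
\end{theorem}

The description uses only the ring $\U$ and the order. So an orientation preserving diffeomorphism of $(\Sigma,B)$ taking the curves of one seed to the curves of another permutes the basis. That is, the basis is invariant under the cluster modular group.

\begin{theorem}\label{EX}
Theorem \ref{MT} applies to the following seeds.
\begin{enumerate}
\item Acyclic seeds: those where, for $i<j$, all crossings of $C_j$ with $C_i$ are positive. They realize all acyclic quivers, and include Kontsevich's recursions \cite{K}.
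\item The faces of a plabic fence, viewed as curves on its conjugate surface.
\item The seeds of the non-commutative moduli space ${\cal A}_{m,\bS}$ of \cite{GK}, for any $m\geq2$. Here $\bS$ is a decorated surface without punctures, such that its genus plus the number of special points is at least $3$, or an annulus with two special points. The basis is invariant under the mapping class group of $\bS$.
\end{enumerate}
\end{theorem}

\paragraph{5. Idea of the proof.}
Let $t^\dagger$ be the end of a reddening sequence from $t$, and $D$ the transition map from $t^\dagger$ to $t$. This is the non-commutative Donaldson--Thomas transformation. Regard it as an infinite matrix whose rows and columns are labeled by the ordered set of paths. The $\vartheta_g$ are the columns of a triangular factor in its Gauss decomposition:
\begin{equation}\label{char}
\vartheta_g=g+(\mbox{larger paths})\ \mbox{ in }t,\qquad
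\vartheta_g=g+(\mbox{smaller paths})\ \mbox{ in }t^\dagger.
\end{equation}
These conditions have a unique formal solution, given by the recursion (\ref{rec}). The main point is that the solution does not change under mutations. This forces it to be finite.

\paragraph{Example.} Let $\Sigma$ be a torus with a hole, and let $C_2$ cross $C_1$ once, positively. Then $D=T_{C_1}T_{C_2}$. Let $g$ meet the curves only at their common point, crossing $C_1$ negatively and $C_2$ positively. Denote by $g_i$ the path $g$ with $C_i$ inserted. Then $g_1<g<g_2$ and $D(g+g_1)=g+g_2$. So $\vartheta_g=g+g_2$.

\paragraph{6. Comments.}
Earlier results on non-commutative cluster algebras concern the Laurent expansions of particular elements, and their positivity. See \cite{K,BR1,LS,Ru} for rank two, \cite{BR2,BHR} for surfaces with $m=2$, and \cite[Theorem 1.9]{GK} for monodromies. Ramani \cite{Ra} describes intersections of non-commutative charts in some cases using determinantal divisors. Wienhard \cite[Section 7]{W} asks for the non-commutative tropical points.

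In the commutative case, canonical bases were constructed by Gross, Hacking, Keel and Kontsevich \cite{GHKK}. Qin \cite{Q} showed that the tropical behaviour does not in general determine the basis. From these two papers we take the idea of bounding a function by comparing a seed with the end of a reddening sequence. Section \ref{s3}.2 adapts the arguments of \cite{BFZ,GHK} to matrices. Bases adapted to two valuations are studied in \cite{BG}, and bases of minimal span are classical in coding theory \cite{KS}. The new ingredient is the order on paths, which is preserved by tropical mutations.

We do not prove that the coefficients of the $\vartheta_g$, or their structure constants, are non-negative. One can also order paths from their final point. The same proof then gives a basis, and we do not know whether it is the same one.

\section{Mutations and the order on paths}\label{s2}

\paragraph{1. One curve.}
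Fix a curve $C$ and the starting point $\beta$. For a lift $\ell$ of $C$, let $I_\ell$ be the set of paths whose endpoints are separated from $\widetilde\beta$ by $\ell$. It is an interval. Since $C$ is simple, any two such intervals are nested or disjoint. The translation $c_\ell\in\pi_1(\Sigma,\beta)$ along $\ell$ is an order preserving bijection of $I_\ell$. It increases every element if paths from $\widetilde\beta$ cross $\ell$ positively, and decreases every element otherwise.

Let $I_{\ell_1}\supset\dots\supset I_{\ell_r}$ be the intervals containing a path $g$. They correspond to the crossings of $g$ with $C$ in minimal position. Put $c_i:=c_{\ell_i}$. The paths
$$c_1^{a_1}\cdots c_r^{a_r}g,\qquad a\in\Z^r,$$
are distinct, and have the same sequence of crossing signs $\varepsilon_i$. We call their span a {\it block}, and identify it with $\Z[z_1^{\pm1},\dots,z_r^{\pm1}]$. Then $V$ is the direct sum of the blocks, and $T_f$ acts on a block as multiplication by $\prod f(z_i)^{\varepsilon_i}$. Define commuting operators on $V$, block by block:
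$$U:=\prod_{\varepsilon_i=1}(1+z_i),\quad L:=\prod_{\varepsilon_i=-1}(1+z_i),\quad u:=\prod_{\varepsilon_i=1}z_i,\quad l:=\prod_{\varepsilon_i=-1}z_i.$$
The last two permute the paths. Writing $\overline T:=T_{C^{-1}}$, we have
\begin{equation}\label{TUL}
T=UL^{-1},\qquad \tw=ul^{-1},\qquad \overline T=T^{-1}\tw.
\end{equation}

\begin{lemma}\label{ord}
i) The maps $u$ and $l$ preserve the order.

ii) The terms of $Ug$ lie between $g$ and $ug$, and the terms of $Lg$ lie between $lg$ and $g$. The extreme terms have coefficient $1$.

iii) If $F,F'\in V$ and $UF'=LF$, then $F=UG$ and $F'=LG$ for a unique $G\in V$.
\end{lemma}

\begin{proof}
i) Let $g<h$ have exactly $k$ common lifts $\ell_1,\dots,\ell_k$. Then $ug=\gamma g'$ and $uh=\gamma h'$, where $\gamma$ is the product of the $c_i$ with $i\leq k$ and $\varepsilon_i=1$. The path $g'$ lies in the next interval containing $g$, or equals $g$ if there is none, and similarly for $h'$. These two intervals, or points, are disjoint. So $g'<h'$. Each factor of $\gamma$ preserves the order on its interval, so $ug<uh$. The case of $l$ is the same.

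ii) Multiplication by $z_i$ increases a path if $\varepsilon_i=1$, and decreases it if $\varepsilon_i=-1$.

iii) On each block, $U$ and $L$ are coprime polynomials.
\end{proof}

\paragraph{2. Expansions.}
A {\it weight} is a homomorphism $\omega:H\to\Z$. It defines a scaling $z^\omega\rho$ of the points of $X_N$, by $\rho(g)\mapsto z^{\omega(g)}\rho(g)$. Let $\wV_\omega$ be the space of series of paths having finitely many terms below any given weight. If $\omega(C)>0$, then $T$ is an automorphism of $\wV_\omega$ of the form $1+$ (terms raising the weight). If $\omega(C)<0$, the same is true for $T\tw^{-1}=T_{1+z^{-1}}$.

Go from $t$ to $s$, choosing between these two maps according to the sign of $\omega$. This is possible for $\omega$ outside finitely many hyperplanes. We get a chart of $s$ and an automorphism $\Phi=1+\dots$ of $\wV_\omega$. If a function has the expression $F\in V$ in this chart, then $\Phi(F)$ gives the Laurent series at $z=0$ of its value at $z^\omega\rho$. We call $\Phi$ the {\it $\omega$-expansion} of the transition map.

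If $\omega$ is positive on the curves of $t$, we get the $t$-normalized chart, and $\Phi$ does not depend on $\omega$. We call it the expansion {\it with base $t$}. The series $\Phi(g)-g$ is finite in each degree, and its degrees are of the form $[g]+\sum d_ie_i$ with $0\ne d\in\N^n$.

\begin{corollary}\label{minmax}
Let $0\neq F\in\U$, and let $t\to t'$ be an admissible mutation. Then
$$\min F^{t'}=l(\min F^t),\qquad \max F^{t'}=u^{-1}(\max F^t),$$
and the coefficients of these terms are unchanged.
\end{corollary}

\begin{proof}
We have $F^t=TF^{t'}$. So $F^t=UG$ and $F^{t'}=LG$ by Lemma \ref{ord}iii). Now use i) and ii).
\end{proof}

Changes of chart preserve the order. So the smallest terms of regular functions in any two seeds are related by an order preserving bijection, and so are the largest terms.

\section{Transition maps}\label{s3}

\paragraph{1. The commutative input.}
For $m\in H$ let $\det^m$ be the function on $X_N$ with $\det^{[g]}=\det\rho(g)$. It is a unit, and
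$$T({\det}^m)={\det}^m\cdot\det(1+C)^{\langle m,C\rangle}.$$
For $N=1$ this is the usual cluster transformation. We write $x^m$ for $\det^m$ in this case, and put $y_i:=x^{e_i}$.

\begin{theorem}[\cite{DWZ}, see also \cite{NZ}]\label{DWZ}
Let $\widetilde e_1,\dots,\widetilde e_n$ be the classes of the curves of a seed $s$ in its $t$-normalized chart.

i) Each $\widetilde e_j$ is a non-negative or a non-positive combination of the $e_i$. Each $e_k$ is a non-negative or a non-positive combination of the $\widetilde e_j$.

ii) If $\langle m,\widetilde e_j\rangle\leq0$ for all $j$, then the monomial $x^m$ of $s$ equals $x^mP(y_1,\dots,y_n)$ in $t$. Here $P$ is a polynomial with
$$P(0,\dots,0,y_k,0,\dots,0)=(1+y_k)^{\max(0,\langle m,e_k\rangle)}.$$
\end{theorem}

Part i) is the sign coherence of $c$-vectors and $g$-vectors. Part ii) is the identity $h_k=\min(0,g_k)$ of \cite{DWZ}.

\paragraph{2. Divisors.}
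Fix $N$. Denote by $X_s$ the copy of $X_N$ assigned to a seed $s$. All of them have the same function field, and we regard their prime divisors as valuations of it. A curve $C_j$ of $s$ is homologically non-trivial, so it is a member of a free basis of $\pi_1(\Sigma)$. Hence the hypersurface $\det(1+C_j)=0$ is irreducible. Let $v_{s,j}$ be this hypersurface in the chart obtained from $s$ by $T_{C_j}$, whether or not the mutation is admissible. For the functions $\det^m$ of $s$ we have
\begin{equation}\label{val}
v_{s,j}({\det}^m)=-\langle m,C_j\rangle.
\end{equation}
Let $\Div(s)$ consist of the prime divisors of $X_s$ together with $v_{s,1},\dots,v_{s,n}$.

\begin{lemma}\label{div}
The set $\Div(s)$ does not depend on $s$.
\end{lemma}

\begin{proof}
Let $t\to t'$ be the mutation at $C=C_k$. The varieties $X_t$ and $X_{t'}$ are isomorphic away from their hypersurfaces $\det(1+C)=0$, which are $v_{t',k}$ and $v_{t,k}$. It remains to show that $v_{t,j}=v_{t',j}$ for $j\neq k$. Exchanging $t$ and $t'$ if necessary, we assume that all crossings of $A:=C_j$ with $C$ are positive. Then $C_j'=A$.

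Let $\rho$ be the generic point of $X_t$. Set
$$\rho':=\rho\circ T_C,\qquad\sigma:=\rho\circ T_A,\qquad\sigma':=\rho'\circ T_A.$$
We express $\sigma'$ via $\sigma$, viewing them as local systems on $\Sigma$. Pick a weight $\omega$ with $\omega(A)=0$ and $\omega(C)>0$. The curve $C$ crosses $A$ only negatively. So $\rho(C)$ is obtained from $\sigma(C)$ by inserting factors $1+\sigma(A)$. It is therefore a polynomial in $\sigma$ of positive weight. For a short path $p$ crossing only $C$ we have $\sigma'(p)=(1+\rho(C))^{\pm1}\sigma(p)$.

Now let $p$ cross only $A$, positively. Let $A^\circ$ be the parallel copy of $A$ through the initial point of $p$, and put $\alpha:=\sigma(A^\circ)$. Then
$$\sigma'(p)=(1+\rho'(A^\circ))(1+\alpha)^{-1}\sigma(p),\qquad
\rho'(A^\circ)=a_0(1+\gamma_1)a_1\cdots(1+\gamma_b)a_b.$$
Here the $a_i$ are the values of $\sigma$ on the arcs of $A^\circ-C$, and $\gamma_i$ is $\rho(C)$ based at the $i$-th crossing. This loop crosses $A$ just before it ends. So $\gamma_i=w_i(1+\alpha_i)$, where $w_i$ is a polynomial of positive weight and $\alpha_i$ is $\sigma(A^\circ)$ based at the same crossing. Note that $\alpha_ia_i\cdots a_b=a_i\cdots a_b\alpha$. Expanding the product according to the last factor $\gamma_i$ that is used, we get
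$$1+\rho'(A^\circ)=(1+P)(1+\alpha),\qquad P:=\sum_i a_0(1+\gamma_1)a_1\cdots(1+\gamma_{i-1})a_{i-1}\,w_i\,a_i\cdots a_b.$$
Therefore $\sigma'(p)=(1+P)\sigma(p)$.

So the map $\psi:\sigma\mapsto\sigma'$ involves only factors $(1+\mbox{positive weight})^{\pm1}$. For every $\sigma$ it is regular at $z^\omega\sigma$ when $z$ is small, and $z^{-\omega}\psi(z^\omega\sigma)\to\sigma$ as $z\to0$. The hypersurface $Z=\{\det(1+\sigma(A))=0\}$ is invariant under the scaling. Hence $\psi$ is regular at its generic point. Since
$$\det(1+\sigma'(A))=\det(1+P)\det(1+\sigma(A)),$$
it maps $Z$ to $Z$. This map is dominant, because a regular function $f$ on $Z$ and $f\circ\psi$ have the same part of lowest weight. So the two valuations coincide.
\end{proof}

\begin{proposition}\label{Laur}
Let $F\in V$ be given in a seed $s$. If $T_{C_j}^{-1}F\in V$ for all curves $C_j$ of $s$, then $F\in\U$. In particular, cluster monomials lie in $\U$.
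\end{proposition}

\begin{proof}
The function $F$ has no poles along $\Div(s)$. By Lemma \ref{div} it is regular on $X_t$ for any $t$ and $N$. Expand it in $t$ for a generic weight $\omega$ and for $-\omega$. The two series have the same homogeneous components as functions on every $X_N$, so they coincide. The weights are bounded below in one and above in the other. So the series is finite.
\end{proof}

\paragraph{3. Transition maps near a wall.}
Fix a seed $t$ and a curve $C=C_k$. Let $t'$ be the chart given by $T=T_C$. In this paragraph the mutation need not be admissible: we use only the chart $t'$ and the mutated quiver.

Choose a weight $\omega_0$ vanishing on $C$ and positive on the other curves of $t$. We call it the {\it level}. It is preserved by $T,U,L,u,l$. Choose a weight $\omega_1$ positive on $C$, and set $\omega_\pm:=M\omega_0\pm\omega_1$ for large $M$. In either chart $t$ or $t'$, the $\omega_+$-expansions are those with base $t$, and the $\omega_-$-expansions are those with base $t'$.

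Consider series which are finite in each degree and supported in finitely many translates of $\Z e_k+\sum_{i\neq k}\N e_i$. Let $\wV_+$, respectively $\wV_-$, consist of those whose support on each line $m+\Z e_k$ is bounded below, respectively above. Expansions with base $t$ act on $\wV_+$, and those with base $t'$ act on $\wV_-$. The series in $\wV_0:=\wV_+\cap\wV_-$ are finite in each level.

\begin{proposition}\label{wall}
Let $s$ be any seed, in its $t$-normalized chart. Put $a:=t$ if $e_k$ is a non-negative combination of the classes of the curves of $s$, and $a:=t'$ otherwise. Then the transition map from $s$ to $a$ has the same expansion with the bases $t$ and $t'$. This expansion is
$$\Phi=1+\sum_{d>0}\Phi_d,$$
where $\Phi_d$ maps $V$ to $V$ and raises the level by $d$.
\end{proposition}

\begin{proof}
Choose $m\in H$ which pairs negatively with all curves of $s$, and let $\xi$ be the function $\det^m$ of $s$. It is a unit on $X_s$, and vanishes along each $v_{s,j}$ by (\ref{val}). All prime divisors of $X_a$ belong to $\Div(t)=\Div(s)$. So $\xi$ is regular on $X_a$, and for any path $g$ of $s$ the function $\xi^pg$ is regular on $X_a$ for large $p$.

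We claim that the part $\xi_0$ of $\xi$ of lowest level on $X_a$ is a unit. Each expansion of the transition map is $1+\dots$ in a suitable chart of $s$. So the parts of $\xi$ of lowest $\omega_\pm$-weight are $\det^{m_\pm}$, where $m_\pm$ do not depend on $N$. Let $N=1$. By Theorem \ref{DWZ}ii), the part of lowest level is
$$x^m(1+y_k)^{\max(0,\langle m,e_k\rangle)}\ \mbox{ in }t,\qquad
x^m(1+y_k)^{\max(0,-\langle m,e_k\rangle)}\ \mbox{ in }t'.$$
By Theorem \ref{DWZ}i) and the choice of $a$, it equals $x^m$ in $a$. So $m_+=m_-=m$. For any $N$, the parts of $\xi_0$ of lowest and highest $\omega_1$-weight are thus both $\det^m$. Hence $\xi_0=\det^m$.

It follows that $\xi^{-1}$, and therefore $g$, expands in the level with regular functions on $X_a$ as coefficients. For large $M$ this is the expansion for both $\omega_+$ and $\omega_-$. So the two non-commutative expansions of $g$ have the same homogeneous components on every $X_N$. They therefore coincide, and lie in $\wV_0$.

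The part of lowest level is a finite sum of $g$ and terms of degrees $[g]+de_k$ with $d>0$. The same holds for $g^{-1}$, and the product of the two sums is $1$. The group ring of a free group has no zero divisors. So there are no terms with $d>0$.
\end{proof}

\paragraph{4. A reddening sequence reverses the curves.}

\begin{lemma}\label{red}
Let $t^\dagger$ be the end of an admissible reddening sequence from $t$. In the $t$-normalized chart, its curves are $C_1^{-1},\dots,C_n^{-1}$.
\end{lemma}

\begin{proof}
Number the curves of $t^\dagger$ so that their classes are $-e_j$. Let $A^{-1}$ be the $k$-th one, and let $C=C_k$. Choose $m_j\in H$ with $\langle m_j,e_i\rangle=K\delta_{ij}$ for some $K>0$. Consider the functions $\xi_j:=\det^{m_j}$ and $f:=\det(1+A)$ of $t^\dagger$. The function $f$ vanishes along $v_{t^\dagger,k}$. So by (\ref{val}) and Lemma \ref{div}, the function
$$f^K\xi_k^{-1}\prod_{j\neq k}\xi_j^p$$
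is regular on $X_t$ for large $p$.

Apply Proposition \ref{wall} to $s=t^\dagger$, for which $a=t'$. It shows that on $X_t$ the parts of lowest level of $f$ and $\xi_j$ are $T(f)$ and $\det^{m_j}\det(1+C)^{K\delta_{jk}}$. Hence $q:=T(f)/\det(1+C)$ is regular on $X_t$.

Scale by $\omega_1$. Since $[A]=[C]$, the function $q$ tends to $1$ as $z\to0$ and is bounded as $z\to\infty$. So $q=1$. As $T$ fixes $\det(1+C)$, we get $\det(1+A)=\det(1+C)$. Thus $A$ and $C$ have the same trace in all representations. Free groups are conjugacy separable, so $A$ and $C$ are homotopic, and hence isotopic.
\end{proof}

\section{Construction of the canonical basis}\label{s4}

\paragraph{1. Opposite seeds.}
Say that $t^\dagger$ is {\it opposite} to $t$ if its curves in the $t$-normalized chart are the $C_i^{-1}$. Denote by $D$ the transition map from $t^\dagger$ to $t$, expanded with base $t$.

Let $t\to t'$ be an admissible mutation at $C$. Let $t'^\dagger$ be the mutation of $t^\dagger$ at $C^{-1}$. Reversing all curves changes neither their crossing signs nor the Dehn twist. So this mutation is admissible, and the curves of $t'^\dagger$ are the $(C_j')^{-1}$.

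\begin{lemma}\label{RS}
The operators $R:=T^{-1}D$ and $S:=DT^{-1}$ have the form $1+\sum_{d>0}R_d$ and $1+\sum_{d>0}S_d$, where $R_d,S_d:V\to V$ raise the level by $d$. The seed $t'^\dagger$ is opposite to $t'$, with the transition map $D'=R\,\overline T$.
\end{lemma}

\begin{proof}
For $s=t^\dagger$ in Proposition \ref{wall} we have $a=t'$, and the transition map is $R$. For $s=t'^\dagger$, the normalized transition map to $t$ is $D\,\overline T\tw^{-1}=S$ by (\ref{TUL}). One of the curves of $s$ is $C$, so $a=t$. This proves the first claim.

The transition map from $t'^\dagger$ to $t'$ is $R\,\overline T$. With base $t'$, both factors expand as $1+\dots$. So the chart of $t'^\dagger$ is $t'$-normalized.
\end{proof}

By Lemma \ref{red} the initial seed $t_0$ of the reddening sequence has an opposite $t_0^\dagger$. Applying the same mutations to both, we assign an opposite $t^\dagger$ to every seed $t$. Every seed is reached from $t_0^\dagger$ by admissible mutations, so every seed is of the form $t^\dagger$.

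\paragraph{2. The Gauss decomposition.}

\begin{lemma}\label{Gauss}
Let $Q=1+\sum_{d>0}Q_d$, where $Q_d:V\to V$ preserves endpoints and raises a given weight by $d$. For any path $g$ there are series $G=g+\sum_{d>0}G_d$ and $G'=g+\sum_{d>0}G'_d$ such that $G=QG'$, all terms of the $G_d$ are larger than $g$, and all terms of the $G'_d$ are smaller than $g$.
\end{lemma}

\begin{proof}
Put $G'_0:=g$. We have to solve
\begin{equation}\label{rec}
G_d-G'_d=\sum_{e=1}^dQ_eG'_{d-e}.
\end{equation}
The right hand side is a finite sum of paths whose weight exceeds that of $g$ by $d$. So it does not contain $g$. Split it into the terms larger and smaller than $g$.
\end{proof}

Apply this to $Q=D$, and denote the series $G$ by $\theta^t_g$. It satisfies (\ref{char}), and has property 3 of Theorem \ref{MT}. It is the only solution of (\ref{char}) in $\wV_+$, for any choice of the curve $C$. Indeed, the difference $E$ of two solutions has only terms larger than $g$, while $D^{-1}E$ has only smaller terms. If $E\neq0$, take its lowest level, and in it a degree which is minimal on its line. In this degree $E$ and $D^{-1}E$ have the same non-zero component, which is impossible.

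Using the transition maps expanded with base $t$, we get an expression of $\theta^t_g$ as a formal series in every seed $s$.

\paragraph{3. Invariance under mutations.}

\begin{proposition}\label{inv}
Let $t\to t'$ be an admissible mutation. In every seed $s$, the series $\theta^t_g$ and $\theta^{t'}_{lg}$ have the same expression.
\end{proposition}

\begin{proof}
We have $TR=ST$. Comparing levels and using (\ref{TUL}), we get $UR_dL=LS_dU$ on $V$. By Lemma \ref{ord}iii) there are operators $Q_d:V\to V$ with
$$R_dL=LQ_d,\qquad S_dU=UQ_d.$$
They raise the level by $d$. Apply Lemma \ref{Gauss} to $Q=1+\sum Q_d$ and the level. We get $G,G'\in\wV_0$ with $RLG'=LG$. Therefore
$$D(LG')=TLG=UG,\qquad D'(\tw^{-1}UG')=RT^{-1}UG'=LG.$$
Now use Lemma \ref{ord}i),ii). The series $UG$ is $g$ plus larger terms, and $LG'$ is $g$ plus smaller terms. By the uniqueness in $\wV_+$,
$$\theta^t_g=UG.$$
The series $LG$ is $lg$ plus larger terms. The series $\tw^{-1}UG'$ is $lu^{-1}(ug)=lg$ plus smaller terms. By the uniqueness in $\wV_-$,
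$$\theta^{t'}_{lg}=LG.$$

The identity $T(LG)=UG$ holds for both expansions of $T$. So the two series have the same expressions in $t$ and in $t'$, and these lie in $\wV_0$. By Proposition \ref{wall}, the passage from one of these two seeds to $s$ is given by a single automorphism of $\wV_0$, whichever base we use.
\end{proof}

\paragraph{4. Proof of Theorem \ref{MT}.}

{\it Finiteness.} Fix a tropical point. By Proposition \ref{inv} it determines a series $\theta^s$ in each seed $s$, which can be computed with any base. Write $s=t^\dagger$. With base $t$, the series $\theta^s$ is supported in a translate of the cone $\sum\N e_i$ of $t$. With base $s$, it is supported in a translate of the opposite cone. It is finite in each degree. Hence it is finite.

So the $\theta^s$ are the expressions of a regular function. We denote it by $\vartheta_g^t$, where $g$ represents the tropical point in $t$. It has properties 2 and 3, and satisfies (\ref{char}).

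\vskip 2mm
{\it The basis property.} The functions $\vartheta_g=\vartheta_g^t$ have distinct smallest terms, so they are independent. Let $F_0\in\U$. As long as $F_i\neq0$, set
$$h_i:=\min F_i^t,\qquad F_{i+1}:=F_i-c_i\vartheta_{h_i},$$
where $c_i$ is the coefficient of $h_i$. Then $h_0<h_1<\cdots$. We show that the process stops.

Choose a weight $\omega$ positive on the curves of $t$. Let $w$ be the largest weight of a term of $F_0$ in $t^\dagger$. Suppose that all terms of $F_i$ in $t^\dagger$ have weight at most $w$. By Corollary \ref{minmax}, $F_i$ and $\vartheta_{h_i}$ have the same smallest term in $t^\dagger$. By property 3 for $t^\dagger$, this is the term of $\vartheta_{h_i}$ of largest weight. So all terms of $\vartheta_{h_i}$ and of $F_{i+1}$ in $t^\dagger$ have weight at most $w$. By (\ref{char}), the path $h_i$ is a term of $\vartheta_{h_i}$ in $t^\dagger$. Thus $\omega(h_i)\leq w$ for all $i$.

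On the other hand, each $h_i$ is either a term of $F_0^t$, or a term of an earlier $\vartheta_{h_j}$ in $t$ with $\omega(h_i)>\omega(h_j)$. So the $h_i$ form a forest with finitely many roots, finite branching and bounded depth. It is finite. This proves property 1.

\vskip 2mm
{\it The characterization.} In $t^\dagger$ the largest term of $\vartheta_g$ is $g$. By Corollary \ref{minmax}, its largest term in $t$ is $\tau(g)$, for an order preserving bijection $\tau$. So for $0\neq F=\sum c_h\vartheta_h$ we have
$$\min F^t=\min\{h:c_h\neq0\},\qquad\max F^t=\tau(\max\{h:c_h\neq0\}).$$
If the smallest term of $F^t$ is $g$, with coefficient $1$, then $\max F^t\geq\tau(g)$. Equality holds only for $F=\vartheta_g$. In particular, the basis does not depend on the reddening sequence.

Finally, a cluster monomial $g$ lies in $\U$ by Proposition \ref{Laur}. Its largest term is $g$, so $\vartheta_g=g$. Theorem \ref{MT} is proved. \qed

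\section{Examples}\label{s5}

In this Section we prove Theorem \ref{EX}.

\paragraph{1. Acyclic seeds.}
Mutate at $C_1,\dots,C_n$ in this order. At the $k$-th step the other curves are $C_i^{-1}$ for $i<k$ and $C_j$ for $j>k$. All of them cross $C_k$ positively. So the mutation is admissible and only reverses $C_k$. The sequence is reddening, and $D=T_{C_1}\cdots T_{C_n}$. Any acyclic quiver arises by plumbing annuli, with a base point on each boundary component.

Take a torus with a hole, with fundamental group $\langle x,y\rangle$, and its cover with the group $\Z/a\Z\times\Z/b\Z$. Let $B$ be the preimage of the base point. The lifts of the curves $x$ and $y$ form an acyclic seed. Paths starting at a given point of $B$ are the elements of $\langle x,y\rangle$. Mutating at all lifts of $y$ inserts $1+y^b$. Up to an automorphism of the free group, this is Kontsevich's map
$$(x,y)\longmapsto(xyx^{-1},(1+y^b)x^{-1}).$$
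Similarly, the lifts of $x$ give the map with exponent $a$. The basis is invariant under the covering group, so it descends to a family in $\Z\langle x^{\pm1},y^{\pm1}\rangle$ parametrised by the free group.

\paragraph{2. Plabic fences.}
Let $\Gamma$ be a bipartite graph on a surface with boundary, and $\Sigma$ its conjugate, or spectral, surface. Let $B$ meet each boundary component of $\Sigma$. In the examples below, the boundaries of the interior faces of $\Gamma$ are simple closed curves on $\Sigma$, and they cross according to the dual quiver. Their classes in $H_1(\Gamma)$ are independent. By Poincar\'e--Lefschetz duality they form a seed.

Casals and Gao \cite{CG} proved that for a plabic fence every sequence of mutations of these curves is admissible. Shen and Weng \cite{ShW} proved that its quiver has a reddening sequence. This gives the second claim.

\paragraph{3. Rank $m$ local systems.}
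Let $\Gamma=\Gamma_m({\cal T})$ be the graph of \cite{GK} assigned to an ideal triangulation ${\cal T}$ of $\bS$. Take a base point on each boundary arc of $\Sigma$ corresponding to a zig-zag. Up to the signs coming from the twisting, paths are the composable monomials in the coordinates $\Delta_E^{\pm1}$ of \cite{GK}.

A two by two move is the mutation at the square face, cf.\ \cite{STW}. Indeed, the four neighbouring faces cross the curve of the square with alternating signs. The move reverses this curve, inserts it into two opposite neighbours, and leaves the other two intact. It is admissible unless two consecutive neighbours are the same face.

By Goncharov and Shen \cite{GS}, under our assumptions on $\bS$ the quiver has a reddening sequence of the following form. First comes a sequence of flips, rotating the special points. Then, for each triangle, comes a sequence of mutations at the faces interior to that triangle, realizing the passage to the dual flags. We check that both parts are admissible.

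A flip in a quadrilateral is a sequence of two by two moves \cite{G}. The neighbours of the square in such a move are labeled by
$$(a+1,b+1,c,d),\quad(a,b+1,c+1,d),\quad(a,b,c+1,d+1),\quad(a+1,b,c,d+1),$$
where $a+b+c+d=m-2$, see \cite{FG1}. So two consecutive neighbours can coincide on $\bS$ only if two adjacent sides of the quadrilateral are glued. This would create a puncture.

Now take a triangle. Its graph $\Gamma_m$ embeds into the honeycomb $\Gamma_{m+3}$ by $(a,b,c)\mapsto(a+1,b+1,c+1)$, so that the faces on its sides become interior. The interior faces of $\Gamma_{m+3}$ are those of the plabic fence of the standard reduced word for the longest permutation. So by \cite{CG} every sequence of mutations is admissible there.

The mutations we need take place in the spectral surface of $\Gamma_m$. Both in $\Sigma$ and in the spectral surface of $\Gamma_{m+3}$, this piece is attached to the rest along arcs. The curve of each face on a side passes through it once, since the three sides are distinct edges of ${\cal T}$. So in both surfaces the crossings with the mutated curve, in minimal position, are determined inside the piece. Hence the sequence is admissible on $\Sigma$.

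Thus Theorem \ref{MT} applies. An element of the mapping class group of $\bS$ acts by a sequence of flips followed by an isomorphism of seeds. So it permutes the basis. Theorem \ref{EX} is proved. \qed

\end{document}
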